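\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\bt}{\mathbf t}
\newcommand{\bx}{\mathbf x}
\newcommand{\bT}{\mathbf T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cF}{\mathcal F}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fb}{\mathfrak b}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\End}{End}

\title{Elliptic fibrations and exact moments}
\author{Claude}
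\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We twist an elliptic curve with full rational $2$-torsion by the values of a polynomial $P$. For $P=t_1Q(t_2,\dots,t_n)$ with $Q$ arbitrary, we show that half of the fibres have $2^\infty$-Selmer corank $0$ and half have corank $1$, and we find asymptotics for the exponential moments. For a second class of $P$, which contains products of any number of general linear forms in three variables, we find the distribution and all moments of the $2$-Selmer group.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Fix distinct integers $r_1,r_2,r_3$, write
\[
E^d:\quad dy^2=(x-r_1)(x-r_2)(x-r_3),
\]
and put $E=E^1$. A non-zero $P\in\Z[t_1,\dots,t_n]$ defines an elliptic fibration with fibres $E^{P(\bt)}$. Let $\rk(\bt)$ be the rank of the fibre, $r_\infty(\bt)$ its $2^\infty$-Selmer corank, and $s(\bt)=\dim\Sel_2(E^{P(\bt)})-2$. Thus $\rk\le r_\infty\le s$. Throughout, $\bt$ runs over the points of $\Z^n\cap[-B,B]^n$ with $P(\bt)\ne0$, and $B\to\infty$.

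Koymans, Pagano and Sofos \cite[Theorem 1.1]{KPS} proved that, for every $\kappa>1$,
\begin{equation}\label{eKPS}
\sum_{\bt}\kappa^{\rk(\bt)}\asymp B^n.
\end{equation}
We obtain asymptotic formulas for two classes of $P$. The first consists of all polynomials multiplied by a new variable.

\begin{theorem}\label{tA}
Let $P=t_1Q(t_2,\dots,t_n)$, where $Q$ is any non-zero integer polynomial. Then $r_\infty(\bt)=0$ and $r_\infty(\bt)=1$ each hold with density $1/2$, and for every $\kappa>1$
\[
\sum_{\bt}\kappa^{r_\infty(\bt)}\sim\frac{1+\kappa}2(2B)^n.
\]
\end{theorem}

In particular $100\%$ of the fibres have rank at most $1$. The recent preprint \cite{OAI} shows that an elliptic curve over $\Q$ with a rational point of order $2$ and $r_\infty\le1$ has rank $r_\infty$. Granting that result, which we use nowhere else, \eqref{eKPS} becomes
\[
\sum_{\bt}\kappa^{\rk(\bt)}\sim\frac{1+\kappa}2(2B)^n .
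\]

The second class needs no such variable. A direction $e\in\Z^n$ \emph{fixes} a polynomial $F$ if $\partial_eF=0$. It \emph{moves} $F$ if it fixes no irreducible factor of $F$.

\begin{definition}\label{dFree}
Let $P=P_1\cdots P_m$ be square-free in $\Q[\bt]$, with $P_i\in\Z[\bt]$ non-constant. A pair $\{i,j\}$ of distinct indices is \emph{free} if, for all $a,b$ (possibly equal) with $\{a,b\}\ne\{i,j\}$, some direction fixes $P_a$ and $P_b$ and moves $P_i$ or $P_j$. The factorization is \emph{connected} if the free pairs form a connected graph on $\{1,\dots,m\}$.
\end{definition}

We call $P$ a \emph{norm} if it is a constant times the norm of a polynomial over a quadratic field. A square-free $P$ with a factor of odd degree is never a norm.

\begin{theorem}\label{tB}
Suppose that $P$ has a connected factorization with $m\ge3$ and is not a norm. Suppose that $E$ has no rational cyclic subgroup of order $4$. Then for every integer $k\ge1$
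\[
\sum_{\bt}2^{ks(\bt)}\sim(2B)^n\prod_{i=1}^k(2^i+1).
\]
For each $r\ge0$, the $\bt$ with $s(\bt)\equiv r\bmod2$ have a density $\theta_r$, and the $\bt$ with $s(\bt)=r$ have density
\[
\theta_r\,2^r\prod_{i=1}^r(2^i-1)^{-1}\prod_{i\ge1}(1+2^{-i})^{-1}.
\]
\end{theorem}

The following square-free polynomials have connected factorizations with $m\ge3$:
\begin{itemize}
\item any product of three non-constant polynomials in disjoint sets of variables;
\item $f_1(L_1(\bt))\cdots f_m(L_m(\bt))$ for $m\geq 3$, with $f_i\in\Z[x]$ non-constant and any three of the linear forms $L_i$ independent;
\item $\prod_{i<j}(t_i-t_j)$ for $n\ge5$.
\end{itemize}
These families can be arbitrarily thin. For instance, $\prod_{i\le m}(t_1+it_2+i^2t_3)$ takes only $O(B^3)$ values, in a range of length about $B^m$.

In Theorem \ref{tB} the limiting upper mean of $\kappa^{\rk}$ is at most $\exp(C(\log2\kappa)^2)$ with $C$ absolute. The fibres of rank at least $r$ have upper density $O(2^{-r(r-1)/2})$, and at least $41\%$ of the fibres have rank at most $1$.

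We do not obtain an asymptotic in \eqref{eKPS} for every $P$. Non-linear polynomials in one variable lie in neither class, and Theorem \ref{tB} determines the law of $s$ but not that of the rank.

\subsection{New ingredients}
The $2$-Selmer group is the kernel of a matrix of Legendre symbols between the primes dividing $P(\bt)$. The sieve of \cite{KPS} discards the rows and columns of the large primes, which costs a constant factor. An asymptotic has to account for them.

For a free pair, we show that all symbols between $P_i(\bt)$ and $P_j(\bt)$ are equidistributed and independent of the rest of the matrix, apart from those with two large primes or a very small prime. The tools are Linnik's use of the large sieve with high powers and the Cauchy--Schwarz arguments of Gowers and Green--Tao \cite{GT}. We prove nothing about symbols between two large primes. Instead we move $\bt$ in a direction fixing $P_i$ and $P_j$. This preserves their few unknown symbols, while the Selmer group changes as if it had been sampled afresh.

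For Theorem \ref{tA} we follow the strategy of Smith \cite{Sm0,Sm1}: at depth $j$, vary $j+2$ primes and isolate a Frobenius symbol that depends on all of them. The argument must be uniform in the twist by $Q(\bt)$, which may be any power of $B$. We achieve this by lifting the Selmer matrix to $\Z_2$ with Fox derivatives, as in the higher R\'edei matrices of Morishita and Hillman--Matei--Morishita \cite{HMM,Mo}. Every unwanted term then omits one of the moving primes and is removed by Cauchy--Schwarz. The use of isogenous curves in \S\ref{ssA} is modelled on \cite{Sm3}.

\subsection{Previous results on ranks}
Silverman \cite{Si} conjectured, for one-parameter families, that almost every fibre has rank at most one more than the generic rank. Theorem \ref{tA} proves the corresponding statement for its fibrations. When $Q$ is constant the densities are due to Smith \cite{Sm0,Sm1,Sm2,Sm3}. His theorems concern a fixed curve, so they cannot be summed over the curves $E^{Q(\bt)}$.

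Koymans and Smith \cite[Theorem 1.4]{KS} extended \eqref{eKPS} to all abelian varieties over number fields. Their bound for the mean of $\kappa^{\rk}$ is $\exp(\kappa^C)$, and their tail bound is $r^{-cr}$, with constants depending on the family. They remark that this growth seems unavoidable with sieve methods. Both theorems above improve these bounds where they apply.

\subsection{Previous results on Selmer groups}
For $P=t_1$, the law in Theorem \ref{tB} was found by Heath-Brown \cite{HB}, Swinnerton-Dyer \cite{SD} and Kane \cite{Ka}. The hypothesis on $E$ is needed already there \cite{Sm3}. Bortolussi \cite{Bo} computed the first moment for the congruent number curve and almost all one-variable polynomials of large height. For a fixed general $P$, only the bound
\begin{equation}\label{eTight}
\sum_{\bt}2^{ks(\bt)}\ll_{E,P,k}B^n\qquad(k\ge1)
\end{equation}
was known. It is proved for every non-zero $P$ in \cite[\S5.2]{KPS}; see also \cite[Example 1.1]{KS}. We use it to discard rare fibres.

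\subsection{Structure of the paper}
In \S\ref{sSel} we describe the $2$-Selmer group by an alternating form. The Legendre symbols in this form are studied in \S\ref{sSym}, and its radical in \S\ref{sMom}. Higher descent is the subject of \S\ref{sHigh}. The two theorems are deduced in \S\ref{sFinal}.

\subsection*{Notation}
\begin{itemize}
\item $\EE$ and $\PP$ denote mean and probability over $\bt$ and any other variables present.
\item $\chi_D$ is the $\F_2$-valued character of $\Q(\sqrt D)$, and $[D/p]=\chi_D(\mathrm{Frob}_p)$. Hilbert symbols also take values in $\F_2$.
\item $\Q(S)\subseteq\Q^*/\Q^{*2}$ is generated by $-1$ and the primes in $S$.
\item $T=E[2]$, with Weil pairing $\langle\ ,\ \rangle$ valued in $\F_2$.
\item A \emph{Lagrangian} in a non-degenerate quadratic space over $\F_2$ is a subspace of half the dimension on which the quadratic form vanishes.
\item Implied constants, and the constants $c>0$, may depend on all fixed data but not on $B$.
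\end{itemize}

\section{Selmer matrices}\label{sSel}
Let $S_0$ be a fixed finite set of places containing $\infty$ and the divisors of $2\prod_{i<j}(r_i-r_j)$. An element $\sigma\in G_\Q$ acts on $E[4]$ as $1+2\Gamma_\sigma$, where $\Gamma\colon G_\Q\to\End(T)$ is an additive homomorphism unramified outside $S_0$. Put $\Gamma_p=\Gamma_{\mathrm{Frob}_p}$. A subspace of $T^k$ is \emph{stable} if every $\Gamma_\sigma$ preserves it.

If $\sigma$ is complex conjugation, then $\Gamma_\sigma$ is an idempotent of rank one. There is a stable line in $T$ exactly when $E$ has a rational cyclic subgroup of order $4$. If there is none, the $\Gamma_\sigma$ therefore generate the algebra $\End(T)$.

We have $H^1(\Q,T)=\Q^*/\Q^{*2}\otimes T$, and likewise for $H_v=H^1(\Q_v,T)$. The \emph{label} of a class $g$ at $p$ is its valuation $g_p\in T$. Let $d$ be square-free and let $L_v\subseteq H_v$ be the Kummer image of $E^d(\Q_v)$. The point $\tau\in T$ has Kummer class
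\[
\delta(\tau)\colon\sigma\mapsto(\Gamma_\sigma+\chi_d(\sigma))\tau.
\]
For $p\notin S_0$, the group $L_p$ is the unramified subgroup if $p\nmid d$, and is the restriction of $\delta(T)$ if $p\mid d$.

The next lemma is a form of a construction in \cite{CSS,SD}. We phrase it with the quadratic forms of \cite{PR}.

\begin{lemma}\label{lForm}
Let $S\supseteq S_0$ be finite. Write $d=d_0\prod_{p\in\cP}p$ with $d_0\in\Q(S)$ and $\cP\cap S=\emptyset$. There is a space $\cU\subseteq\Q(S\cup\cP)\otimes T$ with an alternating form $\cA$ whose radical is $\Sel_2(E^d)$. The label map $\cU\to T^{\cP}$ is onto, and its kernel $\cU_0$ has dimension at most $2|S|$. Moreover
\begin{equation}\label{eForm}
\cA(g,g')=\cA_S(g,g')+\sum_{p\in\cP}\Big\langle(\Gamma_p+[d_0/p])g_p+\sum_{q\in\cP,\,q\ne p}[q/p](g_p+g_q),\ g'_p\Big\rangle,
\end{equation}
where $\cA_S$ has rank $O(|S|)$. In the coordinates $(\Q(S)\otimes T)\oplus T^{\cP}$, both $\cU$ and $\cA_S$ depend only on $S$, $d_0$ and the symbols $[D/p]$ with $D\in\Q(S)$ and $p\in\cP$.
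\end{lemma}

\begin{proof}
Identify $H_v$ with pairs of square classes, so that the Kummer map sends $(x,y)$ to $(d(x-r_1),d(x-r_2))$. Put $c_1=r_2-r_3$, $c_2=r_3-r_1$, $c_3=r_1-r_2$ and
\[
q_v(m_1,m_2)=(-c_1c_3m_2,-c_2c_3m_1)_v.
\]
This vanishes exactly when the conic $c_1m_1x_1^2+c_2m_2x_2^2+c_3m_1m_2x_3^2=0$ has a $\Q_v$-point. As $\sum c_i=\sum c_ir_i=0$, it vanishes on $L_v$. It is a quadratic form whose polar form is the local Tate pairing. For $v\notin S_0$ it vanishes on unramified classes.

Give $H=\bigoplus_{v\in S\cup\cP}H_v$ the form $\sum q_v$, with polar form $b$. Then $L=\bigoplus L_v$ is Lagrangian. By reciprocity and a dimension count, so is $\cG=\Q(S\cup\cP)\otimes T$. Likewise $\cG_S=\Q(S)\otimes T$ is Lagrangian in $\bigoplus_{v\in S}H_v$, and we fix a Lagrangian complement $K_S$ to it. Let $K$ be the sum of $K_S$ and the unramified subgroups at $\cP$. Then $H=\cG\oplus K$.

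Put $\cU=\cG\cap(L+K)$. For $g=\ell+\kappa\in\cU$ with $\ell\in L$ and $\kappa\in K$, set $\cA(g,g')=b(\kappa,g')$. This is well defined, since $L\cap K$ is orthogonal to $\cU$. It is alternating, since the quadratic form vanishes at $g$, $\kappa$ and $g+\kappa$. The element $g$ is in the radical exactly when $\kappa\in\cU^\perp=\cG+(L\cap K)$. This means $\kappa\in L\cap K$, that is, $g\in\cG\cap L=\Sel_2(E^d)$.

For $p\in\cP$, the group $L_p$ is complementary to the unramified subgroup. Hence $g\in\cG$ lies in $\cU$ as soon as its $S$-component lies in $K_S$. This can be arranged by adding an element of $\cG_S$, so the label map is onto. Its kernel lies in $\cG_S$. Finally, the $p$-component of $\kappa$ is $g+\delta(g_p)$. Writing $g=g_0+\sum_q q\otimes g_q$ with $g_0\in\cG_S$ and evaluating at Frobenius gives \eqref{eForm}. The form $\cA_S$ collects the contributions of $g_0$ and of the places in $S$. The last assertion follows from quadratic reciprocity.
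\end{proof}

Order $\cP$, and write $X_{pq}=[p/q]$ when $p$ precedes $q$. By quadratic reciprocity
\begin{equation}\label{eAffine}
\cA(g,g')=\cA_0(g,g')+\sum_{p,q}X_{pq}\langle g_p+g_q,g'_p+g'_q\rangle,
\end{equation}
where $\cA_0$ does not involve the $X_{pq}$. We shall substitute arbitrary values for the $X_{pq}$. The result is still alternating, and we still call its radical $\Sel$. It always contains $\delta(T)$, and $\delta(\tau)$ has label $\tau$ at every $p\in\cP$. The group $\Sel\cap\,\cU_0$ does not depend on the $X_{pq}$.

\begin{lemma}\label{lParity}
The common parity of $s(\bt)$ and $r_\infty(\bt)$ depends only on the class of $P(\bt)$ in $\prod_{v\in S_0}\Q_v^*/\Q_v^{*2}$. It changes if only the real component of this class changes.
\end{lemma}

\begin{proof}
The parities agree because the Cassels--Tate pairing is alternating. Kramer's congruence \cite[Theorem 2.7]{MR} says that $\dim\Sel_2(E^d)-\dim\Sel_2(E)$ has the parity of $\sum_v\dim E(\Q_v)/\mathrm NE(\Q_v(\sqrt d))$. The terms with $v\notin S_0$ are $0$ or $2$. The real term is $1$ for $d<0$ and $0$ for $d>0$.
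\end{proof}

\section{Legendre symbols}\label{sSym}
In \S\S\ref{sSym}--\ref{sHigh} we fix a connected factorization $P=P_1\cdots P_m$ with $m\ge2$, and assume that $P$ is not a norm. This includes $P_1=t_1$, $P_2=Q$ for square-free non-constant $Q$. We also fix finitely many directions witnessing Definition \ref{dFree} for all free pairs. Put
\[
N=\log\log B,\qquad R=(\log N)^2,\qquad y=\exp(N^{10}),\qquad Y=B^{1/N^3}.
\]
A prime is \emph{small} if it is at most $y$, \emph{medium} if it lies in $(y,Y]$, and \emph{large} otherwise. A product of $O(N)$ medium primes is $B^{o(1)}$.

\subsection{Typical fibres}
Let $S$ consist of $S_0$ and the small primes dividing $P(\bt)$. Let $\cP_i$ be the set of primes $p>y$ dividing $P_i(\bt)$ to an odd power, and let $\cP=\bigcup\cP_i$. We call $\bt$ \emph{typical} if the following hold.
\begin{enumerate}
\item[(T1)] No prime $p>y$ divides two of the $P_i(\bt)$. No such prime divides both $P_i(\bt)$ and $\partial_eP_i(\bt)$, where $e$ is one of our directions and moves $P_i$. No $P_i(\bt)$ is divisible by the square of a medium prime.
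\item[(T2)] $|S|\le R$, and $\cP$ contains at most $R$ large primes.
\item[(T3)] Each $\cP_i$ contains between $N/2$ and $2N\deg P$ medium primes.
\item[(T4)] For every $D\ne1$ in $\Q(S)$, at least $N/4$ medium primes $p\in\cP$ have $[D/p]=1$.
\end{enumerate}
A Selmer class with all labels zero is locally trivial at every $p\in\cP$. So (T4) gives
\begin{equation}\label{eInj}
\Sel\cap\,\cU_0=0.
\end{equation}

\begin{lemma}\label{lTypical}
Condition \textup{(T1)} fails with probability $O(1/y)$, and $\bt$ is typical with probability $1-o(1)$.
\end{lemma}

\begin{proof}
Each pair of polynomials in (T1) is coprime, so the geometric sieve \cite[Theorem 3.3]{Bh} bounds the probability of a common prime $p>y$ by $O(1/y)$. The condition $p^2\mid P_i(\bt)$ has density $O(p^{-2})$. This proves the first claim. On average $P(\bt)$ has $O(\log N)$ prime divisors in $[2,y]\cup(Y,B]$, and it has $O(1)$ beyond $B$. This gives (T2).

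Let $F$ be an irreducible factor of $P$, and let $K$ be the field of definition of one of its absolutely irreducible factors. By Lang--Weil, the density of $p\mid F(\bt)$ is $\varrho(p)=a_K(p)/p+O(p^{-3/2})$, where $a_K(p)$ counts the primes of degree one above $p$. So the sum of $\varrho(p)$ over medium primes is $N+O(\log N)$. Let $\mathcal M$ be a set of medium primes, and let $D'\le y^R$ be a square-free product of small primes. For fixed $l$,
\begin{equation}\label{eTuran}
\EE\,1_{D'\mid P(\bt)}\Big(\sum_{p\in\mathcal M}\big(1_{p\mid F(\bt)}-\varrho(p)\big)\Big)^{2l}\ll_l\frac{C^{\omega(D')}}{D'}N^l,
\end{equation}
where $C$ depends only on $P$. Indeed, all moduli in the expansion are $B^{o(1)}$, so we may treat the divisibility conditions as independent. Taking $D'=1$ gives (T3).

Now let $D\ne1$ be square-free with at most $R$ prime factors, all small. As $P$ is not a norm, we can choose $F$ with $\sqrt D\notin K$. Let $\psi$ be the character of $K(\sqrt D)/K$. The standard bound $L(\sigma,\psi)\ll(\log2|D|)^{[K:\Q]}$ for $\sigma\ge1$ gives
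\[
\sum_{p\text{ medium}}\varrho(p)\Big(\frac Dp\Big)=\log L\Big(1+\frac1{\log Y},\psi\Big)+O(\log N)\le O(\log N).
\]
Thus the set $\mathcal M$ of medium primes with $[D/p]=1$ has $\varrho$-mass at least $N/2-O(\log N)$. Apply \eqref{eTuran} with $D'$ the part of $|D|$ outside $S_0$, and sum over $D$. The probability that (T1) and (T2) hold and (T4) fails is $\ll_l(\log y)^CN^{-l}$. This is $o(1)$ for large $l$.
\end{proof}

Order $\cP$ first by the index $i$ and then by size, and name each prime by its position. The \emph{profile} of $\bt$ consists of:
\begin{itemize}
\item the set $S$ and the classes of $P_i(\bt)/\prod_{p\in\cP_i}p$ in $\Q(S)$;
\item the numbers of medium and of large primes in each $\cP_i$;
\item the symbols $[D/p]$ for $D\in\Q(S)$ and $p\in\cP$, and the symbols $X_{pq}$.
\end{itemize}
It determines $(\cU,\cA)$ and whether (T2)--(T4) hold. For given $S$ there are $e^{O(N^2)}$ typical profiles. We call $X_{pq}$ \emph{hard} if $p$ and $q$ are both large, and \emph{soft} otherwise. The symbols \emph{of $\{i,j\}$} are those between $\cP_i$ and $\cP_j$. There are only $e^{O(R^2)}=e^{o(N)}$ ways to assign the hard symbols.

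\subsection{Oscillation results}
\begin{lemma}\label{lLinnik}
Fix $C,c>0$ and let $|\beta_p|\le1$. Let $\mathcal D$ be the set of odd square-free $D\in(y,B^C]$ with
\[
\Big|\sum_{p\text{ medium}}\frac{\beta_p}p\Big(\frac Dp\Big)\Big|>e^{-N^4}.
\]
Then $\sum_{D\in\mathcal D}D^{-c}\ll e^{-N^4}$. The same holds with $(\frac pD)$ in place of $(\frac Dp)$.
\end{lemma}

\begin{proof}
For $D\in\mathcal D$, one of $O(\log B)$ ranges $x<p\le2x$ with $x\ge y$ contributes more than $e^{-2N^4}$. To count such $D\le Z$, raise the sum over this range to the power $l=\lceil2\log Z/\log x\rceil$. The result is a character sum of length $(2x)^l$, and the squares of its coefficients sum to at most $l!\,x^{-l}$. By the large sieve for primitive characters, there are $\ll(2l)^le^{4lN^4}$ such $D$. Since $\log l\ll N$ and $l\le1+2N^{-10}\log Z$, we obtain
\[
\#(\mathcal D\cap[1,Z])\le e^{O(N^4)}Z^{O(N^{-6})}.
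\]
Partial summation over $Z>y$ finishes the proof.
\end{proof}

In particular, for $|\alpha_q|,|\beta_p|\le1$,
\begin{equation}\label{eBilinear}
\sum_{p,q\text{ medium}}\frac{\alpha_q\beta_p}{pq}\Big(\frac pq\Big)\ll Ne^{-N^4}.
\end{equation}

\begin{lemma}\label{lEntropy}
Let $\mathcal B\subseteq\F_2^{\binom r2}$ have density $\beta$. The probability that $\bt$ is typical, and that $\cP$ has exactly $r$ medium primes with mutual symbols in $\mathcal B$, is at most $\beta e^{O(N\log N)}$.
\end{lemma}

\begin{proof}
We may assume $r=O(N)$. A single array of signs $\epsilon_{ab}$ has probability at most
\[
e^{O(N)}\sum_{p_1,\dots,p_r\text{ medium}}\frac1{p_1\cdots p_r}\prod_{a<b}\frac12\Big(1+\epsilon_{ab}\Big(\frac{p_a}{p_b}\Big)\Big).
\]
Expand the product and apply \eqref{eBilinear} to each non-constant term. This gives at most $e^{O(N)}N^r(2^{-\binom r2}+e^{-N^4})$.
\end{proof}

Put $H=\lfloor B^{1/4}\rfloor$ for the rest of this section.

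\begin{lemma}\label{lTwo}
Let $F,G\in\Z[x]$ have bounded degree and coefficients $B^{O(1)}$, and be non-zero modulo every prime $p>y$. Let $\mathcal X,\mathcal X'\subseteq\{1,\dots,H\}$. For $x\in\mathcal X$, let $p_1(x),\dots,p_r(x)$ be distinct primes exceeding $y$ that divide $F(x)\ne0$. Assume that $r=O(N)$, and that whether $p_a(x)$ is large depends only on $a$. Let $q_b(x')$ be similar divisors of $G(x')$ for $x'\in\mathcal X'$. Let $\xi_{ab}\ge0$ be integers, not all even, with $\xi_{ab}=0$ when $p_a$ and $q_b$ are both large. Then
\[
\sum_{x\in\mathcal X}\sum_{x'\in\mathcal X'}\prod_{a,b}\Big(\frac{p_a(x)}{q_b(x')}\Big)^{\xi_{ab}}\ll H^2e^{-N^4/2}.
\]
\end{lemma}

\begin{proof}
Let $\mathbf p(x)$ and $\mathbf q(x')$ be the sublists of medium primes, and write $|\mathbf p|$ for the product of a list. Then $\sum_{\mathbf p}|\mathbf p|^{-1}\le e^{O(N\log N)}$. Let $D\le B^{O(1)}$ be a product of $O(N)$ distinct large primes, possibly $D=1$. Counting roots of $F$ gives
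\begin{equation}\label{eRoots}
\#\{x:\mathbf p(x)=\mathbf p,\ D\mid F(x)\}\le e^{O(N)}\Big(\frac H{|\mathbf p|D}+1\Big)\le e^{O(N)}\frac H{|\mathbf p|D^c}.
\end{equation}
The same holds for $G$.

Suppose first that $\xi_{ab}$ is odd for some large $p_a$ and medium $q_b$. Let $D_l(x)$ be the product of the large $p_{a'}(x)$ with $\xi_{a'l}$ odd, so that $D_b(x)>y$. The symbols with medium numerator depend only on $\mathbf p(x)$ and $x'$. Hence the sum is at most
\[
e^{O(N)}H\sum_{\mathbf p}\sum_{\mathbf q}\frac1{|\mathbf q|}\,\Big|\sum_{x:\,\mathbf p(x)=\mathbf p}\ \prod_{q_l\text{ medium}}\Big(\frac{D_l(x)}{q_l}\Big)\Big|.
\]
Fix $\mathbf p$ and all entries of $\mathbf q$ but $q_b$. Replace the absolute value by a sign $\beta_{q_b}$, and take the sum over $q_b$ inside. By Lemma \ref{lLinnik} and \eqref{eRoots},
\[
\sum_{x:\,\mathbf p(x)=\mathbf p}\Big|\sum_{q\text{ medium}}\frac{\beta_q}q\Big(\frac{D_b(x)}q\Big)\Big|\le e^{O(N)-N^4}\frac H{|\mathbf p|}.
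\]
Summing over the fixed primes gives the claim. The case of medium $p_a$ and large $q_b$ is symmetric.

In the remaining case the summand depends only on $\mathbf p$ and $\mathbf q$. The multiplicity of each list is bounded by \eqref{eRoots} with $D=1$. Fix all primes except a pair with $\xi_{ab}$ odd, and apply \eqref{eBilinear}.
\end{proof}

Now let $F_1,F_2$ be fixed integer polynomials in $n'$ variables. Let $e_1,\dots,e_l$ be fixed directions, each moving $F_1$ or $F_2$, such that $e_1$ fixes $F_2$ and $e_2$ fixes $F_1$. List the primes $p>y$ dividing $F_i(\bx)$ to an odd power, as above. Let $\Psi(\bx)$ be a non-empty product of distinct soft Legendre symbols between the two lists, specified by their positions. We set $\Psi(\bx)=0$ unless the following two conditions hold. Each list has prescribed numbers $O(N)$ of medium and of large primes. No prime $p>y$ divides both $F_i(\bx)$ and $\partial_{e_\nu}F_i(\bx)$ when $e_\nu$ moves $F_i$.

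\begin{lemma}\label{lDirections}
Let $W\le y^{2R}$ be a product of small primes. Let $\bx$ be uniform in a residue class modulo $W$, within a box in $[-B,B]^{n'}$ with sides $\gg B^{1/2}$. If each $g_\nu$ is bounded by $1$ and invariant under translation by $e_\nu$, then
\[
\EE\,\Psi(\bx)\prod_{\nu\le l}g_\nu(\bx)\ll e^{-cN^4}.
\]
\end{lemma}

\begin{proof}
Translate $\bx$ by $W\sum h_\nu e_\nu$ and average over $1\le h_\nu\le H$. The error is $O(B^{-1/5})$. One Cauchy--Schwarz in each $h_\nu$ removes the $g_\nu$. It remains to bound
\[
\EE\prod_{\omega\in\{0,1\}^l}\Psi(\bx_\omega),\qquad\bx_\omega=\bx+W\sum_\nu h_\nu^{(\omega_\nu)}e_\nu.
\]
Mark one symbol of $\Psi(\bx_0)$, with primes $p\mid F_1(\bx_0)$ and $q\mid F_2(\bx_0)$. Suppose that $\omega_\nu=1$ and that $e_\nu$ moves $F_1$. If $p\mid F_1(\bx_\omega)$ and $\Psi(\bx_\omega)\ne0$, then $h_\nu^{(1)}$ is a simple root modulo $p$ of a polynomial determined by the other variables. This has probability $O(1/y)$. We may therefore require $p\nmid F_1(\bx_\omega)$ for all such $\omega$, and likewise for $q$ and $F_2$. Every $e_\nu$ moves $F_1$ or $F_2$, so the marked pair of primes then occurs only for $\omega=0$.

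Translate $\bx$ once more, by $W(xe_1+x'e_2)$ with $1\le x,x'\le H$, and fix everything but $x$ and $x'$. Then $\prod_\omega F_1(\bx_\omega)$ is a polynomial $F(x)$, and $\prod_\omega F_2(\bx_\omega)$ is a polynomial $G(x')$. Each condition imposed so far involves only $x$ or only $x'$. If the sum is non-empty, the condition on derivatives shows that $F$ and $G$ are non-zero modulo every prime exceeding $y$.

Split the values of $x$ according to which of the listed primes of the $F_1(\bx_\omega)$ coincide, and do the same for $x'$. There are $e^{O(N\log N)}$ parts. Lemma \ref{lTwo} applies to each, because the marked pair has exponent $1$.
\end{proof}

\subsection{Resampling}
To \emph{resample} a collection of symbols is to replace them by independent uniform bits. Functions of the profile are set to zero at atypical points.

\begin{proposition}\label{pResample}
\textup{(a)} Let $\{i,j\}$ be free. Let $f=e^{O(N)}$ in absolute value be a function of the profile that does not involve the hard symbols of $\{i,j\}$. Resampling the soft symbols of $\{i,j\}$ changes $\EE f$ by $O(e^{-N^3})$.

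\textup{(b)} Let $\{1,2\}$ and $\{1,3\}$ be free, and let $e$ be one of our directions fixing $P_1,P_2$ and moving $P_3$. Put $\bt_\nu=\bt+h_\nu e$, with $h_1,h_2$ uniform integers in $[1,B^{1/2}]$. Then \textup{(a)} holds for functions of the profiles of $\bt_1$ and $\bt_2$ in two cases: for the symbols of $\{1,2\}$, which the two profiles share, and for the symbols of $\{1,3\}$ at $\bt_1$ alone.
\end{proposition}

\begin{proof}
Let $\bx=\bt$ in (a) and $\bx=(\bt,h_1,h_2)$ in (b). Let $\{i,j\}$ be the pair concerned. Expand $f$ in characters of the symbols to be resampled. The trivial character gives the resampled mean. So fix a non-trivial character $\Psi$ and a value of all the data other than the symbols of this pair. We must bound the mean of $\Psi$ times the indicator of the typical points with these data. By Lemma \ref{lTypical}, dropping the coprimality condition on this pair from (T1) costs $e^{O(N^2)}/y$ in total.

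Let $W$ be the product of the primes in $S$, or in the two sets $S$ in (b). Split into residue classes modulo $W$. On each class the indicator is a product of functions of two kinds. The first kind depends only on the values of $P_a,P_b$ and their derivatives at one point, for some $\{a,b\}\ne\{i,j\}$. It is invariant in a direction given by Definition \ref{dFree}. The second kind occurs only in the last case of (b) and depends only on $\bt_2$. It is invariant in the direction of $h_1$, which moves $P_3(\bt_1)$. So Lemma \ref{lDirections} saves $e^{-cN^4}$ on each class.

In a class that contributes, each prime of $W$ outside $S_0$ divides $P(\bt)$, or $P(\bt_1)P(\bt_2)$ in (b). The densities of these classes, summed over the choices of $S$, total at most $\prod_{p\le y}(1+O(1/p))=N^{O(1)}$. There are $e^{O(N^2)}$ choices for $\Psi$ and the other data.
\end{proof}

\section{Moments}\label{sMom}
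\subsection{Patterns}
Fix $k,J\ge1$ and a typical profile. For $u=(z_1,\dots,z_k,w_1,\dots,w_k)\in\cU^{2k}$ put $\mathcal Q(u)=\sum_\alpha\cA(z_\alpha,w_\alpha)$. Then
\begin{equation}\label{eDetect}
1_{z\in\Sel^k}=|\cU|^{-k}\sum_{w\in\cU^k}(-1)^{\mathcal Q(z,w)}.
\end{equation}
The labels $u_p$ lie in $T^{2k}$. This space carries the non-degenerate quadratic form $\fq(z,w)=\sum_\alpha\langle z_\alpha,w_\alpha\rangle$, with polar form $\fb$. By \eqref{eAffine}, the coefficient of $X_{pq}$ in $\mathcal Q(u)$ is $\fq(u_p+u_q)$.

Cut the medium primes of each $\cP_i$ into $J$ consecutive runs of nearly equal length, called \emph{cells}. The \emph{pattern} of $u$ records the set $U_C=\{u_p:p\in C\}$ for each cell $C$, and the label of each large prime. There are $e^{O(R)}$ patterns. For a pattern $\varpi$ put
\[
I(\varpi)=|\cU|^{-k}\sum_{u\text{ of pattern }\varpi}(-1)^{\mathcal Q(u)}.
\]

Adapting the terminology of \cite{HB}, we call $\varpi$ \emph{unlinked} if $\fq(u_p+u_q)=0$ for every soft symbol $X_{pq}$ of a free pair. In that case $I(\varpi)$ does not depend on those symbols. Otherwise its average over them is zero. We call $\varpi$ \emph{regular} if all the $U_C$ equal one coset of a stable Lagrangian, and this coset contains the labels of the large primes.

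\begin{proposition}\label{pPatterns}
There is $c>0$ such that, with probability $1-o(1)$,
\begin{enumerate}
\item[(T5)] $|I(\varpi)|\le e^{-cN}$ for every unlinked pattern $\varpi$ that is not regular, and for every assignment of the hard symbols.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Case (i): $|U_C|<4^k$ for some cell $C$.} Let $l=\lfloor\sqrt N\rfloor$, and average $I(\varpi)^{2l}$ over all values of the symbols between medium primes. In the expansion each prime has a label in $(T^{2k})^{2l}$. A term survives only if $\fq^{\oplus2l}$ vanishes on all differences of labels of medium primes. These labels then lie in a coset of a subspace on which $\fq^{\oplus2l}$ vanishes. There are $e^{O(l^2)}$ such cosets, each of size at most $4^{2kl}$. A prime in $C$ has at most $(4^k-1)^{2l}$ possible labels. As $|C|\gg N$, the average is at most
\[
e^{O(l^2)}|\cU_0|^{2kl}(1-4^{-k})^{2l|C|}\le e^{-4clN}.
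\]
So $|I(\varpi)|>e^{-cN}$ for a proportion at most $e^{-2clN}$ of the arrays of medium symbols.

Identify $\cU$ with $\cU_0\oplus T^{\cP}$. By \eqref{eForm}, the sizes of the sets of primes, the pattern, and the rest of the form $\cA$ have $e^{O(NR)}$ possibilities in all. This count covers all values of the symbols that involve a large prime. The union of the corresponding bad sets of arrays has density at most $e^{O(NR)-2clN}$. By Lemma \ref{lEntropy} it is met with probability $o(1)$.

\emph{Case (ii): $|U_C|\ge4^k$ for every cell.} Let $\Lambda_C$ be the span of the differences of elements of $U_C$. Let $C$ and $C'$ lie on opposite sides of a free pair. Since $\fq$ vanishes on $U_C+U_{C'}$, the spaces $\Lambda_C$ and $\Lambda_{C'}$ are orthogonal. So both have dimension $2k$, and $U_C$ and $U_{C'}$ are full cosets. Then $\fq$ vanishes on a coset of $\Lambda_C+\Lambda_{C'}$. Hence $\fb$ vanishes on this sum, and $\Lambda_C=\Lambda_{C'}$. By connectedness all the $\Lambda_C$ equal a single space $\Lambda=\Lambda^\perp$.

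Suppose that $\Lambda$ is stable. A rank one idempotent splits it into two subspaces, each contained in the $2k$-th power of a line of $T$. The form $\fq$ vanishes on both and is additive on $\Lambda$, so $\Lambda$ is Lagrangian. The only coset of $\Lambda$ on which $\fq$ vanishes is $\Lambda$ itself. Since $\varpi$ is unlinked and the graph is connected, $\varpi$ is regular.

Suppose that $\Lambda$ is not stable. Choose a linear functional on $\End(T)$ that kills the endomorphisms preserving $\Lambda$ but not the image of $\Gamma$. Its composite with $\Gamma$ is some $\chi_D$ with $1\ne D\in\Q(S)$. By (T4), at least $N/4$ medium primes have $\Gamma_p\Lambda\not\subseteq\Lambda$.

In $I(\varpi)$, weaken the condition on each cell to $u_p\in U_C$ for $p\in C$. This costs $O(|\cU_0|^ke^{-cN})$. The sum now runs over an affine space of size at most $|\cU|^k|\cU_0|^k$, whose direction vectors have all labels in $\Lambda$. By \eqref{eForm}, the polar form of $\mathcal Q$ on these vectors is
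\[
\sum_{p\text{ medium}}\fb(\Gamma_pu_p,u'_p)
\]
up to a form of rank $O(R)$. Its rank $\rho$ is therefore at least $N/4-O(R)$. A quadratic Gauss sum over $\F_2$ saves $2^{-\rho/2}$ on the trivial bound. Since $|\cU_0|=e^{O(R)}$, the claim follows.
\end{proof}

From now on we include (T5) in the definition of typical, for the finitely many $k$ and $J$ in use. It involves neither the hard symbols nor the soft symbols of free pairs, so resampling preserves it.

\subsection{Labels of Selmer classes}
\begin{proposition}\label{pLabels}
With probability $1-o(1)$ the following holds for all $z,w\in\Sel_2(E^{P(\bt)})$. The set $\{(z_p,w_p):p\in\cP\}$ is a coset of a stable subspace of $T^2$, and each of its elements occurs in every cell.
\end{proposition}

\begin{proof}
Take $k=2$ and fix an assignment of the hard symbols. By \eqref{eDetect}, the number of pairs violating the conclusion is a sum of $I(\varpi)$ over certain patterns, none of them regular. Resample the free pairs in turn by Proposition \ref{pResample}(a). Only unlinked patterns remain, so by (T5) the mean number of violations at typical points is $e^{O(R)-cN}$ at most. Now sum over the $e^{o(N)}$ assignments.
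\end{proof}

\subsection{Joint moments}
Assume the hypotheses of Theorem \ref{tB}, and number the factors so that $\{1,2\}$ and $\{1,3\}$ are free. Fix a typical profile with any hard symbols. Resample the soft symbols of $\{1,2\}$ twice, giving $X^0,X^1$. Resample those of $\{1,3\}$ twice, giving $Z^0,Z^1$, and those of the other free pairs once. For $\omega\in\{0,1\}^2$, let $\Sel_\omega$ be the radical obtained with $X^{\omega_1}$ and $Z^{\omega_2}$. Put $M_k=4^k\prod_{i\le k}(2^i+1)$.

\begin{proposition}\label{pJoint}
For every $\Omega\subseteq\{0,1\}^2$, the mean of $\prod_{\omega\in\Omega}|\Sel_\omega|^k$ over the resampled symbols is $M_k^{|\Omega|}+O(e^{-cN})$.
\end{proposition}

\begin{proof}
The $\Gamma_\sigma$ generate $\End(T)$. So the stable Lagrangians in $T^{2k}=T\otimes\F_2^{2k}$ are the spaces $T\otimes\Lambda'$, with $\Lambda'$ maximal isotropic for the standard symplectic form. There are $\prod_{i\le k}(2^i+1)$ of them, and they have $M_k$ cosets in all.

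We claim that the regular patterns belonging to one coset contribute $1+O(e^{-cN})$. Up to this error, they give the sum over all $u$ whose labels lie in the coset. The form $\mathcal Q$ is invariant under translation by $\delta(T)^{2k}$. It is also invariant under $\mathrm{Sp}_{2k}(\F_2)$, because $\cA$ is alternating. So we may take the coset to be $\{z=0\}$. By \eqref{eDetect} and \eqref{eInj}, the sum is then $|\Sel\cap\,\cU_0|^k=1$.

Now expand the product over $\Omega$ by \eqref{eDetect}. The labels lie in $\bigoplus_{\omega\in\Omega}T^{2k}$, with the form $\sum_\omega\fq_\omega$. The coefficient of $X^\epsilon_{pq}$ is $\sum_{\omega_1=\epsilon}\fq_\omega(u_p+u_q)$, and that of $Z^\epsilon_{pq}$ is $\sum_{\omega_2=\epsilon}\fq_\omega(u_p+u_q)$. The mean is the sum of $I(\varpi)$, with $k|\Omega|$ in place of $k$, over the patterns for which every resampled symbol has coefficient zero. These patterns are unlinked, so by (T5) only the regular ones matter.

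A regular pattern with Lagrangian $\Lambda$ occurs exactly when the four partial sums of the $\fq_\omega$ vanish on $\Lambda$. In that case each of the four corresponding projections $\pi$ satisfies $\fb(\pi\Lambda,\Lambda)=0$, so it preserves $\Lambda$. Their products are the projections to the summands. Hence $\Lambda$ is a direct sum of stable Lagrangians, one for each $\omega$. Conversely, every such sum occurs. This gives $M_k^{|\Omega|}$ cosets.
\end{proof}

\section{Higher descent}\label{sHigh}
In this section $P=t_1Q(t_2,\dots,t_n)$, and $d$ is the square-free part of $P(\bt)$. Let $\bT$ be the $2$-adic Tate module of $E$, with Galois action $\rho\equiv1\bmod2$. Put $\rho_d=(-1)^{\chi_d}\rho$.

\subsection{A Selmer matrix over $\Z_2$}
Let $\Sigma$ consist of $\infty$ and the primes up to a power of $B$ that exceeds every $|P(\bt)|$. Let $G$ be the Galois group of the maximal pro-$2$ extension of $\Q$ unramified outside $\Sigma$. For each odd $p\in\Sigma$, take an inertia generator $\sigma_p$ and a Frobenius element at one place above $p$. Conjugate this pair by a Haar random element of $G$. Add fixed elements $\sigma_2$ and $\sigma_\infty$, so that the $\sigma_v$ are dual to the characters $\chi_p$ and $\chi_{-1}$.

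The free pro-$2$ group $\cF$ on the $\sigma_v$ maps onto $G$. Let $\varphi_p\in\cF$ be a Haar random lift of the Frobenius element at $p$. These choices are independent for different $p$ and do not depend on $\bt$. In this section $\EE$ and $\PP$ include them.

A continuous cocycle $\xi\colon\cF\to\bT$ for $\rho_d$ may take any values on the generators. It is then given by Fox's formula
\begin{equation}\label{eFox}
\xi(\gamma)=\sum_v\Big(\int\rho_d\,\mathrm d(\partial_v\gamma)\Big)\xi(\sigma_v).
\end{equation}
Here the Fox derivative $\partial_v\gamma\in\Z_2[[\cF]]$ is viewed as a measure on $\cF$. It does not depend on $d$.

The maximal pro-$2$ quotient of $G_{\Q_v}$ has $n_v$ generators, where $n_\infty=1$, $n_2=3$, and $n_p=2$ otherwise. Fix such generators and lift their images to $\cF$. For odd $p$ use $\sigma_p$ and $\varphi_p$. Let $C_v\subseteq\bT^{n_v}$ be the module of local cocycles whose class comes from $E^d(\Q_v)\widehat\otimes\Z_2$. It has rank $n_v$, and its image modulo $2$ is $L_v$, of dimension $n_v$. So $C_v$ is a direct summand.

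Put $\Sigma_d=S_0\cup\{p\mid d\}$. Evaluating the cocycles that vanish on $\sigma_v$ for all $v\notin\Sigma_d$ gives a square matrix over $\Z_2$,
\[
M\colon\bT^{\Sigma_d}\longrightarrow\bigoplus_{v\in\Sigma_d}\bT^{n_v}/C_v .
\]
For $v\in S_0$ we use a basis of the quotient that depends only on the class of $d$ in $\Q_v^*/\Q_v^{*2}$. For $p\in\Sigma_d\setminus S_0$, the module $C_p$ consists of the cocycles $\gamma\mapsto\frac12(\rho_d(\gamma)-1)x$ with $x\in\bT$. So we may take the $p$-component of $M\xi$ to be
\begin{equation}\label{eRow}
\xi(\varphi_p)+\tfrac12(\rho_d(\varphi_p)-1)\xi(\sigma_p)\in\bT.
\end{equation}

Modulo $2$, the matrix $M$ is the map $\cG\to H/L$ of \S\ref{sSel}, taken with $S=S_0$. Its right kernel is $\Sel_2(E^d)$. By the local pairings, its left kernel is $L\cap\cG^\perp=\Sel_2(E^d)$ as well. A class $w$ in the left kernel acts on the component \eqref{eRow} by $\langle w_p,\cdot\rangle$.

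Let $k_j$ be the number of elementary divisors of $M$ that are divisible by $2^j$. Thus $k_1=s(\bt)+2$, and $k_j$ is non-increasing. A \emph{Selmer cocycle} is a cocycle $G_\Q\to\bT$ whose class comes from $E^d(\Q_v)\widehat\otimes\Z_2$ at every place. Such cocycles factor through $G$, are killed by $M$, and form a module of rank $r_\infty+2$. Therefore
\begin{equation}\label{ekj}
k_j\ge r_\infty(\bt)+2\qquad(j\ge1).
\end{equation}

\subsection{The top symbol}
Fix $j\ge1$. For odd primes $q_1,\dots,q_{j+2}$ in $\Sigma$ put
\[
\vartheta(\mathbf q)=\int\chi_{q_1}\cdots\chi_{q_j}\,\mathrm d(\partial_{q_{j+1}}\varphi_{q_{j+2}})\in\F_2.
\]

\begin{lemma}\label{lTop}
Let $q_i$ be uniform among the primes in $(x_i,2x_i]$, where $y\le x_i\le Y$ and $\log x_{j+2}\ge N^9\log x_i$ for $i\le j+1$. Then, uniformly in $X$,
\[
\EE\sup_{g_1,\dots,g_{j+2}}\Big|\EE_{\mathbf q}(-1)^{\vartheta(\mathbf q)}1_{q_1\cdots q_{j+2}\le X}\prod_ig_i(\mathbf q)\Big|\ll e^{-cN^9},
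\]
where $g_i$ ranges over the functions bounded by $1$ that do not depend on $q_i$.
\end{lemma}

\begin{proof}
Apply Cauchy--Schwarz in each of $q_1,\dots,q_{j+1}$, which replaces $q_i$ by a pair $q_i,q'_i$. These $2j+2$ primes are distinct with probability $1-O(y^{-1/2})$. Fix them, together with the random choices made at them. It suffices to save $e^{-cN^9}$ in the mean of
\begin{equation}\label{eTheta}
\Big|\sum_q(-1)^{\Theta(\varphi_q)}\Big|,
\end{equation}
where $q$ runs over the primes in a subinterval of $(x_{j+2},2x_{j+2}]$. Here $\Theta(\varphi_q)$ is the sum of $\vartheta$ over the $2^{j+1}$ ways of choosing one prime from each pair.

Let $A=\F_2^j$ and $\alpha=(\chi_{q_iq'_i})_{i\le j}\colon\cF\to A$. Let $\eta\colon\cF\to\F_2[A]$ be the cocycle with value $1$ on the generators at $q_{j+1}$ and $q'_{j+1}$, and value $0$ on the others. By Fox's formula, $\Theta(\gamma)$ is the coefficient of $(1,\dots,1)$ in $\eta(\gamma)$. So $\Theta$ factors through the surjection
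\[
(\eta,\alpha)\colon\cF\to\mathcal W=\F_2[A]\rtimes A.
\]
The element $\zeta=\sum_{a\in A}[a]$ is central and lies in the commutator subgroup of $\mathcal W$. Multiplication by $\zeta$ changes $\Theta$.

The quotient of $\mathcal W$ by the image of $\ker(\cF\to G)$ is the Galois group of a field $K$ of bounded degree. This field is unramified outside $2$, $\infty$ and the $2j+2$ fixed primes. The generators at all other odd primes die in $\mathcal W$, so $K$ and the map $\mathcal W\to\mathrm{Gal}(K/\Q)$ do not depend on the choices made at those primes. The images of the $\varphi_q$ in $\mathcal W$ are therefore independent, and each is uniform on the preimage of its Frobenius conjugacy class. Hence the mean of $(-1)^{\Theta(\varphi_q)}$ is $f(\mathrm{Frob}_q)$, for a class function $f$ with $f(g\zeta)=-f(g)$. Such an $f$ is orthogonal to all characters of degree one.

Let $\chi$ be an irreducible character of $\mathrm{Gal}(K/\Q)$ of degree at least two. As $2$-groups are monomial, the Artin $L$-functions of all non-trivial irreducible characters are entire Hecke $L$-functions. The factorization of $\zeta_K$ contains $L(s,\chi)^2$. The standard zero-free region of $\zeta_K$ contains at most one zero, counted with multiplicity \cite[\S8]{LO}, so $L(s,\chi)$ has none there. The prime number theorem \cite[Theorem 5.13]{IK} gives
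\[
\sum_{q\le x}\chi(\mathrm{Frob}_q)\ll x(\log x)^{O(1)}\exp\Big(\frac{-c\log x}{\sqrt{\log x}+\log|\mathrm{disc}\,K|}\Big)\ll xe^{-c'N^9}
\]
for $x\asymp x_{j+2}$, since $\log|\mathrm{disc}\,K|\ll\max_{i\le j+1}\log x_i$. This bounds the mean of the sum in \eqref{eTheta}. Its variance is at most the number of terms.
\end{proof}

\subsection{The descent step}
Call $\bt$ \emph{admissible} if it satisfies the following conditions, where $\ell=\lfloor\sqrt N\rfloor$.
\begin{itemize}
\item $|\Sigma_d|\le5N\deg P$.
\item $t_1=ap_1\cdots p_r$, where $a$ has no medium prime factor, and $p_1<\dots<p_r$ are medium primes not dividing $Q(\bt)$.
\item $\log p_{i+\ell}\ge N^{10}\log p_i$ for all $i\le r-\ell$.
\end{itemize}
If the last condition fails, then $\ell$ prime factors of $t_1$ lie in one of $O(N)$ intervals $(x,x^{N^{20}}]$. This has probability at most $N\cdot O(\log N)^\ell/\ell!=o(1)$. So almost all $\bt$ are admissible.

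Call an admissible $\bt$ \emph{$j$-active} if there are vectors $\hat z,\hat w$ with $M\hat z\equiv0$ and $\hat wM\equiv0\bmod2^j$, and positions $i_1<\dots<i_{j+1}\le i_{j+2}-\ell$, with the following property. Writing $q_\nu=p_{i_\nu}$, the reductions $z,w$ modulo $2$ satisfy
\begin{equation}\label{eActive}
z_{q_\nu}=w_{q_\nu}=0\quad(\nu\le j),\qquad\langle w_{q_{j+2}},z_{q_{j+1}}\rangle=1,\qquad\langle w_{q_{j+1}},z_{q_{j+2}}\rangle=0.
\end{equation}

\begin{proposition}\label{pStep}
For fixed $j$ and $k_0$,
\[
\PP(\bt\text{ is $j$-active},\ k_1\le k_0)\le2\,\PP(k_{j+1}<k_j,\ k_1\le k_0)+o(1).
\]
\end{proposition}

\begin{proof}
Fix $t_2,\dots,t_n$, $a$ and $r$, so that only the $p_i$ vary. Index their rows and columns by position. Let $\Delta$ record the matrix $M\bmod2^j$, the local classes of $d$ at $S_0$, and the values $\chi_d(\varphi_p)$ for $p\in\Sigma_d\setminus S_0$. There are $e^{O(N^2)}$ values of $\Delta$. The value determines $k_1$ and whether $\bt$ is active. For each active value choose $\hat z$, $\hat w$ and the positions once and for all.

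The number $\hat wM\hat z$ is divisible by $2^j$. If $k_{j+1}=k_j$, it is divisible by $2^{j+1}$. Indeed, in Smith normal form an elementary divisor $2^e$ with $e<j$ contributes a multiple of $2^{2j-e}$, and all the others are divisible by $2^{j+1}$. It therefore suffices to show that
\[
\varepsilon=\exp(2\pi i\,\hat wM\hat z/2^{j+1})\in\{\pm1\}
\]
has sum $o(B^n)$ in mean over the active $\bt$ with $k_1\le k_0$.

Fix an active $\Delta$ and all the $p_i$ other than $q_1,\dots,q_{j+2}$. Write $d=d_1q_1\cdots q_{j+2}$. Viewing each $\chi_q$ as valued in $\{0,1\}$, we have
\[
\rho_d=\rho_{d_1}\sum_{I\subseteq\{1,\dots,j+2\}}(-2)^{|I|}\prod_{\nu\in I}\chi_{q_\nu}.
\]
Insert this in \eqref{eFox}, and use the local classes and the values $\chi_d(\varphi_p)$ prescribed by $\Delta$. Each entry of $M$ in row $v$ and column $v'$ takes the form $\sum_I2^{|I|}m_{v,v',I}$. Here $m_{v,v',I}\in\Z_2$ depends on $q_\nu$ only if $\nu\in I$ or $q_\nu\in\{v,v'\}$.

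Modulo $2^j$, each of these terms omits one of the $j+2$ moving primes. The local classes and the values $\chi_d(\varphi_p)$ are sums of terms involving at most two of them. By orthogonality of characters, the indicator of $\Delta$ is thus an average of products $\prod g_\nu$ as in Lemma \ref{lTop}. Each admissibility condition also involves at most two primes, and $|t_1|\le B$ is a bound on $q_1\cdots q_{j+2}$.

Modulo $2^{j+1}$, a term of $\hat wM\hat z$ involves all the moving primes only if $|I|=j$ and $v,v'$ are the other two. As $\rho_{d_1}\equiv1\bmod2$, this term is
\[
2^j\langle w_v,z_{v'}\rangle\int\prod_{\nu\in I}\chi_{q_\nu}\,\mathrm d(\partial_{v'}\varphi_v).
\]
By \eqref{eActive}, only $(v,v')=(q_{j+2},q_{j+1})$ contributes. Hence $\varepsilon$ is $(-1)^{\vartheta(\mathbf q)}$ times another product $\prod g_\nu$.

Split the $q_\nu$ into dyadic ranges. Lemma \ref{lTop} applies to every box that contains an admissible point, and $|t_1|\le2^{j+2}B$ throughout such a box. Each integer $t_1$ arises from at most $r!$ tuples. Summing over everything that was fixed gives at most $e^{O(N^2)-cN^9}B^n$.
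\end{proof}

Call $\bt$ \emph{bad for $E$} if $r_\infty(\bt)\ge2$ and some Selmer cocycle has a reduction $z$ with $z_{p_1}=0$ whose labels on $\cP$ span $T$.

\begin{proposition}\label{pBad}
The points that are bad for $E$ have density zero.
\end{proposition}

\begin{proof}
Fix $J\ge4$. Let $\bt$ be bad, typical and admissible, and let it satisfy Proposition \ref{pLabels}. We show that it is $j$-active for each $j\le J-3$.

Let $\hat z$ be the given cocycle. By \eqref{ekj}, the vectors with $\hat wM\equiv0\bmod2^j$ reduce to a subspace of $\Sel_2(E^d)$ of dimension $k_j\ge4$. So one of them has a reduction $w\notin\{0,z\}$ with $w_{p_1}=0$. The labels $(z_p,w_p)$ form a stable subspace $V\subseteq T^2$ whose first projection is onto. We need $(z',w'),(z'',w'')\in V$ with $\langle w'',z'\rangle=1$ and $\langle w',z''\rangle=0$.

If $V$ contains $(0,\tau)$ with $\tau\ne0$, take this as $(z'',w'')$ and choose $z'$ with $\langle\tau,z'\rangle=1$. Otherwise $V$ is the graph of an endomorphism $\alpha$, and $\alpha\ne0,1$ by \eqref{eInj}. As $V$ is stable, $\alpha$ commutes with a rank one idempotent, so it is itself such an idempotent. Take $(\tau',0)$ and $(\tau'',\tau'')$, where $\tau'$ spans its kernel and $\tau''$ its image.

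Choose primes with label $(0,0)$ in each of the first $j$ cells of $\cP_1$, with label $(z',w')$ in cell $j+1$, and with label $(z'',w'')$ in cell $j+3$. This shows that $\bt$ is $j$-active.

When $k_1\le k_0$, the sequence $k_j$ drops at most $k_0$ times. Summing Proposition \ref{pStep} over $j\le J-3$ gives
\[
\limsup_{B\to\infty}\PP(\bt\text{ is bad},\ k_1\le k_0)\le\frac{2k_0}{J-3}.
\]
Let $J\to\infty$, and then let $k_0\to\infty$ using \eqref{eTight}.
\end{proof}

\section{Proof of main theorems}\label{sFinal}
In both proofs we use that the class of $P(\bt)$ in $\prod_{v\in S_0}\Q_v^*/\Q_v^{*2}$ has a limiting distribution with independent components. This holds because the class is locally constant away from the null set $P=0$.

\subsection{Proof of Theorem \ref{tA}}\label{ssA}
For the statement on densities we may remove square factors from $Q$. If $Q$ is then constant, the densities are given by \cite[Theorem 1.1]{Sm3}. So assume that $Q$ is square-free and non-constant.

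There are finitely many curves $E'$ isogenous to $E$ over $\Q$ with full rational $2$-torsion. Choose $S_0$ to serve for all of them. Let $\bt$ be typical and admissible, let it satisfy Proposition \ref{pLabels} for every $E'$, and suppose that $r_\infty(\bt)\ge2$. We claim that $\bt$ is bad for some $E'$.

The Selmer cocycles have rank at least $4$, so there is a non-zero one $\xi$ with $\xi(\sigma_{p_1})=0$. Its values span a Galois submodule of $\bT$. This has finite index, as $\bT\otimes\Q_2$ is irreducible. Consider the Galois invariant lattices $\bT'\subseteq\bT$ that contain the values of $\xi$ and have trivial action on $\bT'/2\bT'$, and choose a minimal one. It is the Tate module of some $E'$. Moreover $\xi$ is a Selmer cocycle for $E'^d$, because $H^1(\Q_v,\bT')$ modulo the Kummer image is torsion-free.

Let $z$ be the reduction of $\xi$ modulo $2\bT'$. As $z_{p_1}=0$, its labels form a stable subspace $V\subseteq E'[2]$. At each $p\in\cP$ the class $z$ restricts to $\delta(z_p)$, which takes values in $V$. So $z$ modulo $V$ is unramified outside $S$ and trivial at every $p\in\cP$. By (T4) it is zero. Thus $\xi$ takes values in the preimage $\bT''\subseteq\bT'$ of $V$. Since $V$ is stable, every $\frac12(\rho(\sigma)-1)$ preserves $\bT''$, so the action on $\bT''/2\bT''$ is trivial. Minimality gives $V=E'[2]$, which proves the claim.

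By Proposition \ref{pBad}, we have $r_\infty(\bt)\le1$ with density one. The sign of $P(\bt)$ is equidistributed, so each parity has density $1/2$ by Lemma \ref{lParity}. By \eqref{eTight} and Cauchy--Schwarz, a set of density zero contributes $o(B^n)$ to $\sum\kappa^{r_\infty(\bt)}$. This gives the asymptotic formula. \qed

\subsection{Proof of Theorem \ref{tB}}
Fix a class $\mathfrak c\in\prod_{v\in S_0}\Q_v^*/\Q_v^{*2}$. The profile determines whether $P(\bt)\in\mathfrak c$, without reference to the $X_{pq}$. On typical points put
\[
f=1_{P(\bt)\in\mathfrak c}\big(|\Sel|^k-M_k\big).
\]
We show that $\EE f\ll e^{-cN}$. We omit errors $O(e^{-N^2})$ from the notation.

Let $e,\bt_1,\bt_2$ be as in Proposition \ref{pResample}(b). For an assignment $\psi$ of the hard symbols of $\{1,2\}$, let $f^\psi$ be $f$ computed with $\psi$ in their place. For an assignment $\phi$ of all the hard symbols, define $f_\phi$ likewise. These functions are taken to be zero if the numbers of large primes do not match the assignment.

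The event that the true hard symbols of $\{1,2\}$ equal $\psi$ is invariant under translation by $e$. Split $\EE f$ according to $\psi$, average over the translates $\bt+he$, and apply Cauchy--Schwarz. This removes the event and gives
\[
|\EE f|^2\le e^{o(N)}\max_\psi\EE f^\psi(\bt_1)f^\psi(\bt_2).
\]
By Proposition \ref{pResample}(b), we may replace the soft symbols of $\{1,2\}$ by a random array $X$. Summing over the possible values of the other hard symbols, we find
\[
|\EE f|^2\le e^{o(N)}\max_{\phi,\phi'}\EE\,\big|\EE_Xf_\phi(\bt_1;X)f_{\phi'}(\bt_2;X)\big|.
\]
The square of the last mean is at most
\[
\EE\,f_\phi(\bt_1;X^0)f_\phi(\bt_1;X^1)f_{\phi'}(\bt_2;X^0)f_{\phi'}(\bt_2;X^1).
\]
By Proposition \ref{pResample}(b) again, we may replace the soft symbols of $\{1,3\}$ at $\bt_1$ by a random array $Z$. Take the mean over $Z$ inside and apply Cauchy--Schwarz. Each $\bt_\nu$ has the law of $\bt$ up to an error $O(B^{-1/2})$. So the square of the last display is at most
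\[
\EE\prod_{\omega\in\{0,1\}^2}f_\phi(\bt;X^{\omega_1},Z^{\omega_2})\ \cdot\ \EE f_{\phi'}(\bt;X^0)^4.
\]
Resample the remaining free pairs in each factor by Proposition \ref{pResample}(a), and apply Proposition \ref{pJoint}. The second factor is $O(1)$. The first is
\[
\sum_{\Omega\subseteq\{0,1\}^2}(-M_k)^{4-|\Omega|}M_k^{|\Omega|}+O(e^{-cN})=O(e^{-cN}).
\]
Hence $\EE f\ll e^{-cN}$.

By \eqref{eTight}, the atypical points contribute $o(1)$ to every moment. So on each class $\mathfrak c$ of positive density, the mean of $2^{ks(\bt)}$ tends to $4^{-k}M_k=\prod_{i\le k}(2^i+1)$. Summing over all $\mathfrak c$ proves the first assertion.

By Lemma \ref{lParity}, the parity of $s$ is constant on each class, so the densities $\theta_r$ exist. Heath-Brown \cite[\S8]{HB} showed that these limiting moments, for a law supported on one parity, force the limiting mass at $r$ to be
\[
2^r\prod_{i\le r}(2^i-1)^{-1}\prod_{i\ge1}(1+2^{-i})^{-1}.
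\]
Summing over the classes of the right parity proves the second assertion. \qed

\begin{thebibliography}{99}
\bibitem{Bh} M. Bhargava. The geometric sieve and the density of squarefree values of invariant polynomials. arXiv:1402.0031.
\bibitem{Bo} G. Bortolussi. Ranks of fibers in random elliptic surfaces. arXiv:2611.11432.
\bibitem{CSS} J.-L. Colliot-Th\'el\`ene, A.N. Skorobogatov and P. Swinnerton-Dyer. Hasse principle for pencils of curves of genus one whose Jacobians have rational 2-division points. \textit{Invent. Math.} \textbf{134} (1998), 579--650.
\bibitem{GT} B. Green and T. Tao. Linear equations in primes. \textit{Ann. of Math.} \textbf{171} (2010), 1753--1850.
\bibitem{HB} D.R. Heath-Brown. The size of Selmer groups for the congruent number problem, II. \textit{Invent. Math.} \textbf{118} (1994), 331--370.
\bibitem{HMM} J. Hillman, D. Matei and M. Morishita. Pro-$p$ link groups and $p$-homology groups. In \textit{Primes and knots}, Contemp. Math. 416, Amer. Math. Soc., 2006.
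\bibitem{IK} H. Iwaniec and E. Kowalski. \textit{Analytic number theory}. Amer. Math. Soc., 2004.
\bibitem{Ka} D. Kane. On the ranks of the 2-Selmer groups of twists of a given elliptic curve. \textit{Algebra Number Theory} \textbf{7} (2013), 1253--1279.
\bibitem{KPS} P. Koymans, C. Pagano and E. Sofos. Elliptic fibrations and $3\cdot2^k$. arXiv:2409.02080.
\bibitem{KS} P. Koymans and A. Smith. Tamagawa ratios and unbounded Selmer moments. arXiv:2606.31649.
\bibitem{LO} J.C. Lagarias and A.M. Odlyzko. Effective versions of the Chebotarev density theorem. In \textit{Algebraic number fields}, Academic Press, 1977, 409--464.
\bibitem{MR} B. Mazur and K. Rubin. Ranks of twists of elliptic curves and Hilbert's tenth problem. \textit{Invent. Math.} \textbf{181} (2010), 541--575.
\bibitem{Mo} M. Morishita. Analogies between knots and primes, 3-manifolds and number rings. arXiv:0904.3399.
\bibitem{OAI} OpenAI. A pointwise 2-converse for elliptic curves with rational two-torsion. Preprint, September 2026, github.com/openai/math.
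\bibitem{PR} B. Poonen and E. Rains. Random maximal isotropic subspaces and Selmer groups. \textit{J. Amer. Math. Soc.} \textbf{25} (2012), 245--269.
\bibitem{Si} J. Silverman. Divisibility of the specialization map for families of elliptic curves. \textit{Amer. J. Math.} \textbf{107} (1985), 555--565.
\bibitem{Sm0} A. Smith. $2^\infty$-Selmer groups, $2^\infty$-class groups, and Goldfeld's conjecture. arXiv:1702.02325.
\bibitem{Sm1} A. Smith. The distribution of $\ell^\infty$-Selmer groups in degree $\ell$ twist families I. arXiv:2207.05674.
\bibitem{Sm2} A. Smith. The distribution of $\ell^\infty$-Selmer groups in degree $\ell$ twist families II. arXiv:2207.05143.
\bibitem{Sm3} A. Smith. The Birch and Swinnerton-Dyer conjecture implies Goldfeld's conjecture. arXiv:2503.17619.
\bibitem{SD} P. Swinnerton-Dyer. The effect of twisting on the 2-Selmer group. \textit{Math. Proc. Cambridge Philos. Soc.} \textbf{145} (2008), 513--526.
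\end{thebibliography}
\end{document}
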